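\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\reg}{reg}

\title{Uniform torsion bounds in the homology of graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for each $k$, a single positive integer annihilates the torsion in the homology of the space of $k$ ordered particles in every graph. For unordered configuration spaces, we obtain a bound depending only on the homological degree, settling a problem that originates in work of Miyata, Proudfoot, and Ramos. Both results come from a splitting theorem: the chain complex of $k$ ordered particles in any graph is a direct summand of a sum of such complexes for minors drawn from a finite list.
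\end{abstract}
\maketitle

\section{Introduction}

Configuration spaces of graphs have explicit finite models, yet little is known about their integral homology that applies to all graphs at once. Torsion is the clearest instance. In the unordered setting, only elements of order two had been observed until An showed that every finite order occurs \cite{An}. In the ordered setting, Hainaut, Knudsen, and Wawrykow \cite{HKW} computed the asymptotic Betti numbers of a fixed graph over every field, and they deduced that torsion is asymptotically negligible as the number of particles grows. Here we let the graph vary, and we show that its complexity alone cannot produce torsion of large order.

Write $F_k(\Gamma)$ and $U_k(\Gamma)$ for the ordered and unordered configuration spaces of $k$ particles in the graph $\Gamma$. Their fundamental groups are the pure and full graph braid groups.

\begin{theorem}\label{thm:ordered}
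For every $k\geq0$, there is an integer $a_k>0$ that annihilates the torsion subgroup of $H_*(F_k(\Gamma);\Z)$ for every graph $\Gamma$.
\end{theorem}

For unordered configurations, the number of particles may be left free.

\begin{theorem}\label{thm:unordered}
For every $i\geq0$, there is an integer $b_i>0$ that annihilates the torsion subgroup of $H_i(U_k(\Gamma);\Z)$ for every graph $\Gamma$ and every $k\geq0$.
\end{theorem}

Both theorems follow from a statement about chains. Let $D_k(\Gamma)$ be the cellular chain complex of Abrams's discretized configuration space. It computes the homology of $F_k(\Gamma)$ once $\Gamma$ has been sufficiently subdivided, and a model of $\Gamma'$ as a minor of $\Gamma$ induces a chain map $D_k(\Gamma')\to D_k(\Gamma)$ (see Section \ref{sec:basic}).

\begin{theorem}\label{thm:splitting}
For every $k\geq0$, there is a finite set $\mathcal G_k$ of graphs such that, for every graph $\Gamma$, the identity of $D_k(\Gamma)$ is a sum of composites of chain maps
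\[D_k(\Gamma)\to D_k(\Gamma')\to D_k(\Gamma),\qquad \Gamma'\in\mathcal G_k,\]
in which the second map is induced by a model. In particular, $D_k(\Gamma)$ is a direct summand of a direct sum of complexes $D_k(\Gamma')$ with $\Gamma'\in\mathcal G_k$.
\end{theorem}

\begin{remark}
By An's theorem, the dependence on $i$ in Theorem \ref{thm:unordered} cannot be removed. Our constants are not effective. We do not decide whether one may take $a_k=1$, which is the folklore conjecture recorded in \cite{HKW}, nor do we obtain a bound depending only on the degree in the ordered case.
\end{remark}

\subsection{Torsion}
Theorem \ref{thm:unordered} was announced in the first version of \cite{MPR} as a consequence of a categorical form of the graph minor theorem. The proof of the categorical statement turned out to have a gap, and the statement was subsequently treated as a conjecture; see \cite{MR,AS} for discussion. We do not use it.

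Among earlier results, Ko and Park \cite{KP} showed that all torsion in $H_1(U_k(\Gamma))$ has order two. Chettih and L\"utgehetmann \cite{CL} proved that ordered configuration spaces of trees with loops have torsion-free homology. Proudfoot and Ramos \cite{PR} bounded the torsion in $H_i(U_k(\Gamma))$ in terms of $i$, $k$, and the first Betti number of $\Gamma$.

The universal coefficient theorem gives an exact counterpart, in large characteristic, to the asymptotic field independence found in \cite{HKW}.

\begin{corollary}
If the prime $p$ does not divide $a_k$, then the mod $p$ and rational Betti numbers of $F_k(\Gamma)$ agree for every $\Gamma$. If $p$ divides neither $b_i$ nor $b_{i-1}$, then the $i$th mod $p$ and rational Betti numbers of $U_k(\Gamma)$ agree for every $\Gamma$ and $k$.
\end{corollary}

\subsection{Universal generators}
The map induced by a model of $\Gamma'$ lands in a subgraph whose homeomorphism type lies in a finite list depending only on $\Gamma'$. Thus Theorem \ref{thm:splitting} also provides, for each $k$, finitely many types of subgraph whose classes generate $H_*(F_k(\Gamma))$ for every $\Gamma$. Integral generation of this kind would not by itself bound torsion, since a sum of unboundedly many generators can have large order. The splitting says more: one list works for all coefficient groups at once.

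\subsection{Outline of argument}
Call a graph \emph{reducible} if the identity of $D_k(\Gamma)$ is a sum of maps factoring through proper minors. We prove that all but finitely many graphs are reducible, using three mechanisms.

If $\Gamma$ contains a long strip of bounded width, then a signed combination of shifts along the strip removes one of its blocks. In the other two cases, we push particles out of a nested sequence of regions, one particle at a time. Each push requires completing the relative cycles in a region to absolute cycles. If $\Gamma$ has a large clique minor, we complete them by sending each particle to its own branch set. If $\Gamma$ has neither a strip nor a large clique minor, then a counting argument finds copies of the region, and the cycles can be completed using these copies.

Section \ref{sec:discrete} contains the foundations. Section \ref{sec:toward} deduces the main results from three propositions, which are proved in Sections \ref{sec:strips}, \ref{sec:twins}, and \ref{sec:cliques}.

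\subsection{Conventions}
Graphs are finite and may have loops, multiple edges, and isolated vertices. A path is \emph{trivial} if it consists of one vertex, and disjoint paths share no vertex. Homology is integral unless otherwise indicated. The number $k\geq1$ is fixed except where it is explicitly varied; the case $k=0$ is trivial.

\section{Discrete configurations}\label{sec:discrete}

This section introduces the chain complexes and the graph-theoretic language used throughout. Its main result is Lemma \ref{lem:peel}, which pushes one particle out of a region.

\subsection{Basic notions}\label{sec:basic}
A vertex \emph{touches} itself, and an edge touches its endpoints. A tuple of cells is \emph{disjoint} if no vertex is touched by two of its entries. Write $C(\Gamma)$ for the cellular chain complex. For a finite set $I$, the disjoint $I$-tuples span a subcomplex $D_I(\Gamma)\subseteq C(\Gamma)^{\otimes I}$, denoted $D_k(\Gamma)$ when $I=\{1,\ldots,k\}$.

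\begin{theorem}[Abrams \cite{Ab}; see also \cite{PS}]\label{thm:abrams}
If $\Gamma$ is obtained by subdividing each edge of a graph into $k+1$ edges, then $H_*(D_k(\Gamma))\cong H_*(F_k(\Gamma))$.
\end{theorem}

A \emph{model} of $\Gamma'$ in $\Gamma$ assigns disjoint subtrees of $\Gamma$, called \emph{branch sets}, to the vertices of $\Gamma'$, and distinct edges outside these trees to the edges of $\Gamma'$, respecting incidence. We also choose a \emph{center} vertex in each branch set. There results a chain map $C(\Gamma')\to C(\Gamma)$ sending a vertex to its center and an edge to the corresponding edge, prolonged at both ends to the centers. The image of a cell touches only the branch sets of vertices touched by that cell, so we obtain chain maps $D_I(\Gamma')\to D_I(\Gamma)$. This is a discrete form of the functoriality for minors found in \cite{ADK}.

\begin{definition}
A graph $\Gamma$ is \emph{reducible} if the identity of $D_k(\Gamma)$ is a sum of composites of chain maps $D_k(\Gamma)\to D_k(\Gamma')\to D_k(\Gamma)$, where each $\Gamma'$ has fewer cells than $\Gamma$ and the second map is induced by a model.
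\end{definition}

\begin{remark}\label{rem:isolated}
The complex $D_k(\Gamma)$ splits as a direct sum according to the set of isolated vertices occurring in a tuple. In particular, a graph with more than $k$ isolated vertices is reducible.
\end{remark}

\subsection{Sides and linkages}
A \emph{side} is a set $A$ of edges, which we also regard as a subgraph with vertex set $V(A)$. We write $|A|$ for its number of edges. Its \emph{boundary} $\partial A$ is the set of vertices of $A$ incident with an edge outside $A$. For $A\neq\varnothing$, set
\[\rho(A)=\frac{|\partial A|+1}{|A|}.\]
The function $|\partial A|$ is submodular and invariant under complementation, so
\begin{equation}\label{eq:posi}
|\partial(A\setminus B)|+|\partial(B\setminus A)|\leq|\partial A|+|\partial B|.
\end{equation}

For $E\subseteq A$, a \emph{linkage} of $E$ in $A$ is a family of disjoint paths with edges in $A\setminus E$, one starting at each vertex of $\partial E$, and all ending in $\partial A$. Such paths meet $V(E)$ only at their initial vertices. The linkage is \emph{tight} if its paths meet $\partial A$ only at their last vertices, which can always be arranged by truncation.

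We say that $E$ is \emph{linked} in $A$ if it has a linkage. By Menger's theorem, this holds if and only if no side between $E$ and $A$ has smaller boundary than $E$. Linkages of $E$ in $B$ and of $B$ in $A$ concatenate to a linkage of $E$ in $A$.

A \emph{bridge} of a vertex set $X$ is either a single edge with its ends in $X$ or the set of edges meeting one component of $\Gamma-X$. We need two standard properties of graphs with an excluded minor.

\begin{lemma}\label{lem:sparse}
Fix $t\geq4$. The following hold in graphs with no $K_t$ minor, with constants independent of the graph.
\begin{enumerate}
\item For every $\eta>0$, there is an $r$ such that every side $A$ has a partition into sides $P$ with $|P|\leq r$ and
\[\sum_P(|\partial P|+1)\leq\eta|A|+|\partial A|+1.\]
\item There is a constant $C_t$ such that, for every family $\mathcal B$ of bridges of $X$ and every $X'\subseteq X$, the sets $V(E)\cap X'$ with $E\in\mathcal B$ take at most $C_t(|X'|+1)$ distinct values, and their sizes sum to at most $C_t(|X'|+|\mathcal B|)$. Fewer than $t$ bridges contain any given $t$ vertices of $X$.
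\end{enumerate}
\end{lemma}
\begin{proof}
By the separator theorem \cite{AST}, a side with $m\geq2$ edges has treewidth $O(\sqrt m)$. It therefore splits into two sides, each with at least $m/3$ edges, having $O(\sqrt m)$ vertices in common. Splitting repeatedly until all parts have at most $r$ edges increases the displayed sum by $O(|A|/\sqrt r)$, as in \cite{Fr}. This proves (1).

For (2), contract each component of $\Gamma-X$ to a vertex, and subdivide each single-edge bridge. We obtain a bipartite graph on $X'$ and $\mathcal B$ with no $K_t$ minor. Such a graph has linearly many edges, has linearly many distinct neighborhoods in $X'$ \cite{G+}, and does not contain $K_{t,t}$.
\end{proof}

\subsection{Germs and closings}
A cell is \emph{in} the side $A$ if it is an edge of $A$ or a vertex of $V(A)\setminus\partial A$. The remaining cells form a subgraph $\Gamma\setminus A$. The tuples with at most $j$ entries in $A$ span a subcomplex $\F_j^A\subseteq D_k(\Gamma)$. We have
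\[\F_k^A=D_k(\Gamma),\qquad \F_0^A=D_k(\Gamma\setminus A),\qquad \F_j^{A^+}\subseteq\F_j^A\ \text{ for }A\subseteq A^+.\]

\begin{definition}
The \emph{germ complex} $G_I(A)$ is the quotient of $D_I(\Gamma)$ by the tuples having an entry not in $A$. A \emph{closing} of $A$ is a collection of chain maps $\sigma:G_I(A)\to D_I(\Gamma)$, for $I\subseteq\{1,\ldots,k\}$, that are right inverse to the projections.
\end{definition}

A linear map $f$ between complexes spanned by tuples is \emph{monotone} at a vertex set $R$ if every vertex of $R$ touched by a tuple occurring in $f(x)$ is touched by $x$. This property is preserved by sums and composites.

\begin{lemma}\label{lem:peel}
Let $A\subseteq A^+$, let $j\geq1$, and let $z:D_k(\Gamma)\to\F_j^{A^+}$ be a chain map. Suppose that, for each $I$ of size $j$, the identity of $D_{I^c}(\Gamma\setminus A^+)$ is a sum of chain maps $\psi_\beta$, each monotone at $\partial A$ and with image in $D_{I^c}(\Gamma_\beta)$ for a subgraph $\Gamma_\beta\subseteq\Gamma\setminus A^+$. Suppose that $\sigma_\beta$ is a closing of $A$ that is monotone at $V(\Gamma_\beta)$.

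Then there are chain maps $z_\beta:D_k(\Gamma)\to D_k(\Gamma)$ such that $z-\sum_\beta z_\beta$ takes values in $\F_{j-1}^A$. The values of $z_\beta$ involve only cells of $\Gamma_\beta$ and cells used by $\sigma_\beta$. If $z$, $\psi_\beta$, and $\sigma_\beta$ are monotone at $R$, then so is $z_\beta$.
\end{lemma}
\begin{proof}
Let $\bar z$ be the composite of $z$ with the projection to $\F_j^A/\F_{j-1}^A$. A tuple of $\F_j^{A^+}$ with $j$ entries in $A$ has no further entry in $A^+$. Hence $\bar z$ is a chain map into
\[\bigoplus_{|I|=j}G_I(A)\otimes D_{I^c}(\Gamma\setminus A^+),\]
whose values involve only disjoint tuples $x\otimes y$. Set $z_\beta=(\sigma_\beta\otimes\psi_\beta)\bar z$, using the summand to which $\beta$ belongs.

A vertex touched both by $x$ and by a cell of $\Gamma\setminus A^+$ lies in $\partial A$. Monotonicity of $\psi_\beta$ therefore shows that $\psi_\beta(y)$ is disjoint from $x$, and monotonicity of $\sigma_\beta$ shows that it is disjoint from $\sigma_\beta(x)$. Thus $z_\beta$ takes values in $\F_j^A$, and its reduction modulo $\F_{j-1}^A$ is $(1\otimes\psi_\beta)\bar z$. These reductions sum to $\bar z$. The remaining claims follow from the formula.
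\end{proof}

\section{Toward the main results}\label{sec:toward}

We now state the three criteria for reducibility and derive the main theorems from them. Passing to Theorem \ref{thm:unordered} requires one further, algebraic, argument.

\subsection{Main reduction}
Given a nondecreasing function $q:\Z_{\geq0}\to\Z_{>0}$, say that a side $A$ is \emph{$q$-isoperimetric up to order $C$} if $|E|\leq q(|\partial E|)$ for every $E\subseteq A$ with $|\partial E|\leq C$.

\begin{proposition}\label{prop:strip}
Given $c,r_1,r_2,\ldots$, there is an $M$ such that a graph is reducible whenever it has sides $A_1\subsetneq\cdots\subsetneq A_M$ with $|\partial A_j|\leq c$ and $|A_j|\leq r_j$.
\end{proposition}

\begin{proposition}\label{prop:iso}
Given $t\geq4$ and $q$, there are $C$ and $\epsilon>0$ such that a graph with no $K_t$ minor is reducible whenever it has a side $A$ with $\rho(A)\leq\epsilon$ that is $q$-isoperimetric up to order $C$.
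\end{proposition}

\begin{proposition}\label{prop:clique}
There is a $t\geq4$ such that every graph with a $K_t$ minor is reducible.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:splitting}]
By induction on the number of cells, it suffices to show that there are finitely many irreducible graphs up to isomorphism. Suppose otherwise. These graphs have no $K_t$ minor by Proposition \ref{prop:clique}, and they have unboundedly many edges by Remark \ref{rem:isolated}.

Call a collection of nonempty sides of irreducible graphs \emph{ample} if it is closed under passage to nonempty subsets and contains sides with arbitrarily small $\rho$. The collection $\mathcal A_{-1}$ of all such sides is ample. Given an ample collection $\mathcal A_{c-1}$, we claim that there is a number $q(c)$ for which
\[\mathcal A_c=\{A\in\mathcal A_{c-1}: |E|\leq q(c)\text{ for all }E\subseteq A\text{ with }|\partial E|\leq c\}\]
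is ample.

If not, then for every $n$ there is an $\epsilon_n>0$ such that each member of $\mathcal A_{c-1}$ with $\rho\leq\epsilon_n$ contains a side with more than $n$ edges and boundary of size at most $c$. By Lemma \ref{lem:sparse}(1), there is an $r(n)$ such that each member with $\rho\leq\epsilon_n/2$ contains a member with $\rho\leq\epsilon_n$ and at most $r(n)$ edges. It therefore contains a side $E$ with $|\partial E|\leq c$ and $n<|E|\leq r(n)$.

Choose $n_1=1$ and $n_{j+1}\geq\max\{r(n_j),2(c+1)/\epsilon_{n_j}\}$. A side with more than $n_{j+1}$ edges and boundary of size at most $c$ has $\rho\leq\epsilon_{n_j}/2$. Working downward, we find, for every $M$, an irreducible graph with sides $A_1\subsetneq\cdots\subsetneq A_M$ satisfying $|\partial A_j|\leq c$ and $|A_j|\leq r(n_j)$. This contradicts Proposition \ref{prop:strip} and proves the claim.

We may choose $q$ nondecreasing. For every $C$, the collection $\mathcal A_C$ contains sides with arbitrarily small $\rho$ that are $q$-isoperimetric up to order $C$. This contradicts Proposition \ref{prop:iso}.
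\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ordered}]
Let $a_k$ annihilate the torsion in $H_*(D_k(\Gamma'))$ for all $\Gamma'\in\mathcal G_k$. Subdivide $\Gamma$ and apply Theorems \ref{thm:abrams} and \ref{thm:splitting}.
\end{proof}

\subsection{Bounding the number of particles}
For a graph without isolated vertices, $\bigoplus_kH_*(U_k(\Gamma))$ is the homology of the reduced \'Swi\k{a}tkowski complex \cite{Sw,ADK}
\[S=\bigotimes_v\big(R\otimes\delta_v\to R\big).\]
Here $R$ is the integral polynomial ring on the edges, the tensor product is over $R$, and $\delta_v$ is spanned by the differences of half-edges at $v$. The differential sends a difference of half-edges to the difference of the corresponding edges. Edges have degree $0$ and weight $1$, the group $\delta_v$ has degree $1$ and weight $1$, and weight records the number of particles.

Fix a prime power $m$, and consider finitely generated graded modules $M$ over a polynomial ring over $\Z/m$. Write $\reg M$ for the Castelnuovo--Mumford regularity, defined by local cohomology at the ideal $R_+$ of the variables, and write $M^0$ for the submodule of $R_+$-power torsion. We use the following standard facts \cite[Ch.~16]{BS}.
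\begin{itemize}
\item The module $M$ is generated in weights at most $\reg M$.
\item Regularity satisfies the usual inequalities in short exact sequences. It is unchanged by adjoining variables or by making the residue field infinite.
\item If a linear form $\ell$ is a nonzerodivisor on $M/M^0$, then $\reg M$ is the larger of $\reg M/\ell M$ and the top weight of $M^0$.
\end{itemize}

The next lemma is due to Derksen and Sidman over a field \cite{DS}. Their argument works over $\Z/m$.

\begin{lemma}\label{lem:DS}
Suppose that $M$ is generated in weights at most $r$ and has finitely many quotients $M_v$ with $\reg M_v\leq r$. If the kernel of $M\to M_v$ is annihilated by a homogeneous ideal $I_v$, and $\sum_v I_v=R_+$, then $\reg M\leq r+1$.
\end{lemma}
\begin{proof}
We induct on the number of variables, the case of none being clear. After making the residue field infinite, a general linear form $\ell$ is part of a basis and is a nonzerodivisor on $M/M^0$ and on each $M_v/M_v^0$. The hypotheses pass to $M/\ell M$, so $\reg M/\ell M\leq r+1$.

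An element $u\in M^0$ of weight greater than $r+1$ therefore has the form $\ell u'$, with $u'\in M^0$. The weight of $u'$ exceeds $r$, so $u'$ vanishes in every $M_v$. Hence $R_+u'=0$ and $u=0$.
\end{proof}

\begin{lemma}\label{lem:weight}
The $R$-module $H_i(S\otimes\Z/m)$ is generated in weights at most $2i$.
\end{lemma}
\begin{proof}
Work over $\Z/m$, and let $S$ denote any complex obtained from a \'Swi\k{a}tkowski complex by omitting some tensor factors. Write $Z_i$ and $B_i$ for its cycles and boundaries. We prove by induction that $\reg S_i/B_i\leq2i$. Since $S_i$ is free on generators of weight $i$, this implies that $\reg B_i\leq2i+1$ and $\reg Z_{i+1}\leq2i+2$, and the lemma follows.

The images of the $\delta_v$ span a direct summand of the linear forms, and $S$ is extended from the symmetric algebra on this summand. We may thus assume that the ideals $I_v$ generated by these images sum to $R_+$. The case $i=0$ is then clear.

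For $i\geq1$, let $S^v\subseteq S$ be obtained by omitting the factor at $v$, and put $N_v=B_i(S)+Z_i(S^v)$. Taking the component involving $\delta_v$ gives an exact sequence
\[0\to Z_i(S^v)\to N_v\to\delta_v\otimes B_{i-1}(S^v)\to0.\]
By induction, $\reg N_v\leq2i$, so $\reg S_i/N_v\leq2i-1$. For $a\in\delta_v$ and $z\in Z_i(S^v)$, we have $\partial(a\otimes z)=\partial(a)z$. Hence $I_vN_v\subseteq B_i(S)$, and Lemma \ref{lem:DS} applies to $S_i/B_i$ with $r=2i-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unordered}]
The transfer for the covering $F_k(\Gamma)\to U_k(\Gamma)$ shows that $k!\,a_k$ annihilates the torsion in $H_*(U_k(\Gamma))$. Let $b_i$ be a common multiple of these numbers for $k\leq2i+2$.

Adding an isolated vertex replaces $U_k$ by $U_k\sqcup U_{k-1}$, so we may assume that there are none. A class in $H_i(S)$ of prime power order $m$ is the Bockstein of a class in $H_{i+1}(S\otimes\Z/m)$. The Bockstein is $R$-linear. By Lemma \ref{lem:weight}, our class is therefore an $R$-linear combination of torsion classes of weight at most $2i+2$, each of which is annihilated by $b_i$.
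\end{proof}

\section{Strips}\label{sec:strips}

In this section we prove Proposition \ref{prop:strip}. Given a row of blocks, each a minor of the next, we would like to shift them all forward and leave the first position empty. There is no room at the far end, so some block must be discarded. A signed combination of choices makes the discarded block invisible to any $k$ particles.

\subsection{Signed shifts}
The combination we need is a form of the designs that Buss and Pitassi constructed for the induction principle \cite{BP}. A \emph{descent} of a binary sequence is a pair of consecutive entries $(1,0)$.

\begin{lemma}\label{lem:design}
For $d\geq0$ and $m=2^{d+1}$, there is a function $\mu_d:\{0,1\}^m\to\Z$ with sum $1$, supported on sequences beginning with $1$ and ending with $0$, with the following property. If values prescribed on at most $d+1$ coordinates exhibit a descent, then $\mu_d$ sums to zero over the sequences having these values.
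\end{lemma}
\begin{proof}
Let $\mu_0$ be the point mass at $(1,0)$. Writing $\mathbf0$ and $\mathbf1$ for the point masses at the constant sequences, define
\[\mu_{d+1}=\mu_d\times\mathbf0+\mathbf1\times\mu_d-\mu_d\times\mu_d.\]
No term has a descent across the middle. Suppose that values on at most $d+2$ coordinates exhibit a descent in the left half. The second term contributes nothing. If all these coordinates lie in the left half, then the first and third terms cancel. Otherwise, each of them contributes zero by induction. The right half is treated symmetrically.
\end{proof}

A \emph{strip} is a sequence of sides $A_0\subsetneq A_1\subsetneq\cdots$ with boundaries of equal size, together with a linkage of each in the next. The linkages concatenate to disjoint \emph{strands}. We require that each strand be either trivial throughout, in which case its vertex is an \emph{apex}, or nontrivial at every step.

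The \emph{block} $T_j$ is the graph with edges $A_j\setminus A_{j-1}$, rooted at the vertices of $\partial A_{j-1}$ and $\partial A_j$, which are labeled by their strands. The strip is \emph{increasing} if each $T_j$ has a model in $T_{j+1}$ with corresponding roots as centers.

\begin{lemma}\label{lem:compress}
Let $A_0\subsetneq\cdots\subsetneq A_m$ be an increasing strip with $m=2^{6k+1}$, and put $U=A_m\setminus A_0$. There is a chain endomorphism $\varphi$ of $D_k(\Gamma)$ that factors through the map induced by a model of a graph with fewer cells. It is a linear combination of tensor powers of maps that fix each cell not in $U$ and send each cell in $U$ to a chain in the subgraph $U$, with coefficients summing to $1$.
\end{lemma}
\begin{proof}
Let $\xi=(\xi_1,\ldots,\xi_m)$ lie in the support of $\mu=\mu_{6k}$, and put $\xi_0=0$. Define a linear endomorphism $f_\xi$ of $C(\Gamma)$ as follows. A vertex of $\partial A_j$ goes to the vertex of $\partial A_{j+\xi_j}$ on the same strand. Cells outside the blocks are fixed. On the remaining cells of $T_j$, the map depends on $(\xi_{j-1},\xi_j)$:
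\begin{itemize}
\item for $(0,0)$, it is the identity;
\item for $(1,1)$, it is induced by the model of $T_j$ in $T_{j+1}$;
\item for $(0,1)$, it is induced by the same model, with the branch sets of the initial roots prolonged back along the strands to centers in $\partial A_{j-1}$;
\item for $(1,0)$, it is zero, and we say that $T_j$ is \emph{discarded}.
\end{itemize}
Set $\varphi=\sum_\xi\mu(\xi)f_\xi^{\otimes k}$.

Say that a cell \emph{meets} $T_j$ if it is an edge of $T_j$ or touches a vertex of $T_j$ other than an apex. A tuple $x$ meets at most $3k$ blocks. The values of $f_\xi^{\otimes k}$ on $x$ and its faces depend only on the at most $6k$ coordinates adjacent to these blocks. By Lemma \ref{lem:design}, in computing $\varphi$ on $x$ and its faces we may omit every $\xi$ that discards a block met by $x$.

For each remaining $\xi$, the prescriptions above fit together to form a model of the subgraph generated by the entries of $x$. Indeed, the only non-apex vertices of the $\partial A_j$ that are identified by $f_\xi$ are the two ends of a strand in a discarded block. It follows that $\varphi(x)\in D_k(\Gamma)$ and $\partial\varphi(x)=\varphi(\partial x)$.

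Finally, let $\Gamma'$ be obtained by contracting the strands in $T_1$ and deleting the other edges of $T_1$, together with its vertices off the strands. It has a model in $\Gamma$ with centers in $\partial A_0$ for the contracted strands. Since $\xi_1=1$, each $f_\xi$ factors through the induced map $C(\Gamma')\to C(\Gamma)$. The preceding argument applies to the factored maps, so $\varphi$ factors through $D_k(\Gamma')$.
\end{proof}

\begin{corollary}\label{cor:strip}
A graph containing an increasing strip with $(k+1)2^{6k+1}$ blocks is reducible.
\end{corollary}
\begin{proof}
Divide the strip into $k+1$ parts, obtaining disjoint sides $U_i$ and maps $\varphi_i$. Every tuple has no entry in some $U_i$. This property is preserved by the other $\varphi_j$, and $1-\varphi_i$ annihilates tuples having it. Hence $(1-\varphi_0)\cdots(1-\varphi_k)=0$. Expanding this product expresses the identity as a sum of maps of the required form.
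\end{proof}

\subsection{Proof of Proposition \ref{prop:strip}}
Suppose that no $M$ works. For each $j$, there are finitely many isomorphism types of chains $A_1\subsetneq\cdots\subsetneq A_j$ with marked boundaries. By K\"onig's lemma, there is an infinite such chain, each initial segment of which occurs in an irreducible graph. The boundary of any subset of any $A_j$ is determined by these data.

Let $c_0\leq c$ be least such that every $A_j$ is contained in a finite side with boundary of size at most $c_0$. For some $j$, no finite side containing $A_j$ has smaller boundary. We may therefore replace our chain by one whose boundaries all have size $c_0$ and in which each side is linked in the next. After discarding an initial segment and merging consecutive blocks, we have an infinite strip.

We now use the graph minor theorem in its rooted form: graphs with a fixed number of labeled roots are well-quasi-ordered by rooted minors \cite{RS20,RS23}. It implies that all but finitely many blocks are rooted minors of infinitely many later blocks. Far enough along the strip, any union of consecutive blocks is thus a rooted minor of a union of consecutive blocks starting immediately after it. To see this, send the blocks, in order, to later blocks, and bridge the gaps along the strands.

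Merging once more, we obtain an infinite increasing strip. A long initial segment occurs in an irreducible graph, contradicting Corollary \ref{cor:strip}. \qed

\section{Twins}\label{sec:twins}

This section proves Proposition \ref{prop:iso}. We first show that copies of a side, suitably connected to the rest of the graph, give rise to a closing. We then find such copies by counting.

\subsection{Closings from twins}

\begin{definition}
Let $E\subseteq A$. A \emph{twin} of $E$ in $A$ consists of a side $E'\subseteq A\setminus E$, an isomorphism $\theta:E\to E'$ that preserves boundaries and fixes $V(E)\cap V(E')$ pointwise, and linkages $\cL$ of $E$ and $\cL'$ of $E'$ in $A$, subject to the following conditions.
\begin{enumerate}
\item The paths starting at $v$ and $\theta(v)$ end at the same vertex.
\item The linkage $\cL'$ has no edge in $E$ and no vertex in $V(E)\setminus V(E')$.
\item Each vertex of $V(E)\cap\partial A$ lies in $V(E')$ and is a trivial path of both linkages.
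\end{enumerate}
The twin is \emph{clean} if both linkages are tight and $V(E')\cap\partial A=V(E)\cap\partial A$.
\end{definition}

The two linkages are allowed to cross. If $A$ is linked in $A'$, then concatenation with a tight linkage turns a twin in $A$ into a twin in $A'$.

The formula in the next proof is modeled on the shearing map used by Milnor and Moore to prove freeness over a Hopf algebra \cite{MM}.

\begin{lemma}\label{lem:closing}
Let $E_0\subseteq\cdots\subseteq E_{k+1}$ be sides such that $V(E_a)\cap\partial E_b$ is the same set $Y$ for all $a<b$. If $E_{j-1}$ has a clean twin in $E_j$ for $1\leq j\leq k$, then $E_0$ has a closing that uses only the subgraph $E_k$ and is monotone at $\partial E_{k+1}$.
\end{lemma}
\begin{proof}
Write $H=E_0$, and use the subscript $j$ for the data of the twin in $E_j$. Follow $v\in\partial H$ along the linkages to obtain vertices $v=v_0,v_1,\ldots,v_k$, with $v_j\in\partial E_j$. We have $Y\subseteq\partial H$, and the paths starting in $Y$ are trivial.

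Let $H_j$ be the union of $H$ and these paths up to the vertices $v_j$. Let $H_j'$ be the union of $\theta_j(H_{j-1})$ and the paths of $\cL_j'$ starting at the vertices $\theta_j(v_{j-1})$. Both are copies of $H$ with disjoint legs ending at the vertices $v_j$, and by cleanness they meet $\partial E_j$ only in these vertices. Moreover, $H_j'$ has no edge in $E_{j-1}$. It can meet $V(E_{j-1})$ only in a vertex $v_{j-1}$ fixed by $\theta_j$, and such a vertex lies on the leg corresponding to $v$.

Let $O_j$ be the union of the paths from $v_j$ to $v_k$ and the graphs $H_i'$ with $i>j$. It meets $V(E_j)$ exactly in the vertices $v_j$. Form the abstract graph $X_j$ from the disjoint union of $H$ and $O_j$ by identifying $v$ with $v_j$. Thus $X_0$ is a subgraph of $E_k$. In each $X_j$, we give the phrase ``in $H$'' the meaning it has in $\Gamma$, and we write $\F_m\subseteq D_I(X_j)$ for the span of the tuples with at most $m$ entries in $H$.

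There are two models of $X_j$ in $X_{j-1}$, both inducing the identity on $O_j$. The first sends $H$ to itself and uses the path from $v_{j-1}$ to $v_j$ as the branch set of $v_j$. The second sends $H$ to its copy in $H_j'$ and uses the legs of $H_j'$ as branch sets. Write $f$ and $f'$ for the induced maps. They have the following properties.
\begin{itemize}
\item They agree on cells not in $H$.
\item For a cell $c$ in $H$, the chain $f(c)-c$ involves no cell in $H$.
\item No value of $f'$ involves a cell in $H$, and $f'(c)$ touches a vertex of $\partial H$ only if $c$ touches that vertex in $X_j$.
\end{itemize}

For $J\subseteq I$, define $\pi_J:D_I(X_j)\to D_I(X_{j-1})$ on a tuple as follows. If some entry indexed by $J$ is not in $H$, the result is zero. Otherwise, keep these entries and apply $f'$ to the rest. The third property shows that the result is a combination of disjoint tuples with exactly $|J|$ entries in $H$. It also shows that $\partial\pi_J-\pi_J\partial$ takes values in $\F_{|J|-1}$. Put
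\[\Theta_j=f^{\otimes I}-\sum_{|J|=j-1}\pi_J.\]
Then $\partial\Theta_j-\Theta_j\partial$ takes values in $\F_{j-2}$. By the first two properties, $\Theta_j(\F_{j-1})\subseteq\F_{j-2}$.

Let $n=|I|$, and let $w_n:G_I(H)\to D_I(X_n)$ be the linear map sending each tuple to itself. The map $\partial w_n-w_n\partial$ takes values in $\F_{n-1}$. Define $w_{j-1}=\Theta_jw_j$. The identity
\[\partial w_{j-1}-w_{j-1}\partial=\Theta_j(\partial w_j-w_j\partial)+(\partial\Theta_j-\Theta_j\partial)w_j\]
shows inductively that $\partial w_j-w_j\partial$ takes values in $\F_{j-1}$. Since $\F_{-1}=0$, the map $w_0$ is a chain map. None of the $\Theta_j$ changes the terms with all entries in $H$, so the maps $w_0$ form a closing.

Finally, $X_0$ meets $\partial E_{k+1}$ only in $Y$, and $f$ and $f'$ are monotone at $Y$.
\end{proof}

\subsection{Finding twins}

\begin{lemma}\label{lem:twin}
Given $t\geq4$, $q$, and $\epsilon>0$, there are $C$ and $\epsilon'>0$ with the following property. Suppose that $\Gamma$ has no $K_t$ minor, and that $A$ is $q$-isoperimetric up to order $C$ with $\rho(A)\leq\epsilon'$. Then some $E\subsetneq A$ with $\rho(E)\leq\epsilon$ and $|V(E)\cap\partial A|<t$ has a twin in $A$.
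\end{lemma}
\begin{proof}
We will have $C\geq t$. Consider bridges of a set $X$ that are contained in $A$. At most $q(t)$ of them meet $X$ in any given set of fewer than $t$ vertices, since their union has boundary in that set. Lemma \ref{lem:sparse}(2) thus gives a constant $\kappa$, depending only on $t$ and $q(t)$, such that these bridges satisfy
\begin{equation}\label{eq:bridges}
\sum_E(|\partial E|+1)\leq\kappa(|X|+1).
\end{equation}
Let $r$ be given by Lemma \ref{lem:sparse}(1) for $\eta=\epsilon/4\kappa$, and set
\[c=2r((2r)!+1),\qquad C=\max\{4c,t\},\qquad L=q(4c)+1.\]
Let $\omega\geq L$ be sufficiently large in terms of all these constants, and put $\epsilon'=1/\omega$.

\emph{Step 1: a side that cannot be split.} Among the sides linked in $A$ that satisfy
\begin{equation}\label{eq:B}
|B|\geq L\quad\text{and}\quad|B|\geq\omega(|\partial B|-2c),
\end{equation}
choose $B$ with the fewest edges. Such sides exist, since $A$ is one. The isoperimetric condition gives $|\partial B|>4c$, so $|B|\geq\omega|\partial B|/2$.

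We claim that, if $B=B_1\sqcup B_2$ and the two parts have at most $c$ common vertices, then one part has fewer than $L$ edges. Otherwise $|\partial B_i|>4c$ for both $i$. Since
\[|\partial B_1|+|\partial B_2|\leq|\partial B|+2c,\]
we get $|\partial B_i|<|\partial B|$. The same inequality shows that some $B_i$ satisfies \eqref{eq:B}. A side of least boundary between $B_i$ and $B$ is then a proper subset of $B$, is linked in $A$, and satisfies \eqref{eq:B}. This contradiction proves the claim.

\emph{Step 2: many linked copies.} Among the partitions of $B$ into sides with boundaries of size at most $2r$, choose one minimizing $\sum_P|\partial P|$. This sum is at most $\eta|B|+|\partial B|+1$, and each part has at most $q(2r)$ edges.

Each part is linked in $B$. Indeed, if $P$ is not, choose $P'$ of least boundary between $P$ and $B$. For any other part $Q$, we have $|\partial(P'\setminus Q)|\geq|\partial P'|$, so $|\partial(Q\setminus P')|\leq|\partial Q|$ by \eqref{eq:posi}. Replacing $P$ by $P'$ and each $Q$ by $Q\setminus P'$ would decrease the sum.

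Let $X$ be the union of the boundaries of the parts, so that $\partial B\subseteq X$ and $|X|+1\leq2\eta|B|$. Each bridge $E$ of $X$ in $B$ lies in a part $P$, with $\partial E=V(E)\cap X\subseteq\partial P$. It is therefore linked in $B$. By \eqref{eq:bridges}, the bridges with $\rho>\epsilon$ contain at most half the edges of $B$. Hence at least $|B|/(2q(2r))$ bridges have $\rho\leq\epsilon$.

Call a vertex \emph{light} if it is incident with fewer than $L$ edges of $B$. Let $\nu(u)$ be the set of endpoints of paths in $B$ that start at $u$, have length at most $L$, and have all vertices light except possibly the last. We have $|\nu(u)|\leq L^{L+1}$. Discard every bridge containing a light vertex of $\nu(z)$ for some $z\in\partial B$. This removes at most $L^{L+2}|\partial B|$ bridges.

The remaining bridges have boundedly many isomorphism types, and they meet $\partial B$ in at most $C_t(|\partial B|+1)$ different sets. By taking $\omega$ large and applying the sunflower lemma, we find as many of them as we wish with the following properties.
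\begin{itemize}
\item Any two have the same set of common vertices, called the \emph{kernel}.
\item They are identified with one another by compatible isomorphisms that preserve boundaries and fix the kernel.
\item They meet $\partial B$ in the same subset of the kernel, which has size less than $t$ by Lemma \ref{lem:sparse}(2).
\end{itemize}
Let $\lambda\leq2r$ be the common size of their boundaries. Call the boundary vertices outside the kernel the \emph{petal} of a bridge. The petals are disjoint and avoid $\partial B$.

\emph{Step 3: common endpoints.} Fix one of these bridges, $E^0$, and let $Z\subseteq\partial B$ be the set of endpoints of a tight linkage of it in $B$. Since the sets $\nu(u)$ have bounded size, we may choose a family $\mathcal E$ of $\lambda!+1$ other bridges so that no petal in $\mathcal E$ meets $\nu(u)$ when $u$ lies in $Z$ or in the boundary of another member of $\mathcal E$.

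We claim that each $E\in\mathcal E$ has $\lambda$ disjoint paths in $B$ from $\partial E$ to $Z$ that avoid the petals of the other members. If not, then $\partial E$ is separated from $Z$ by the union $W'$ of these petals and a set $W$ with $|W|<\lambda$. We have $|W'|\leq c$. Let $B_1$ consist of the edges meeting those components of $B-W'$ that meet $\partial E$, and let $B_2=B\setminus B_1$. By Step 1, one of these sides has fewer than $L$ edges.

Suppose it is $B_1$. Some path of a linkage of $E$ in $B$ avoids $W$. Its vertices are light until it first meets the petal of another member. If it meets such a petal, we contradict the choice of $\mathcal E$. If it does not, then $E$ would have been discarded.

Suppose it is $B_2$. Some path of the linkage of $E^0$ avoids $W$. Following it backward from $Z$, we conclude in the same way that either a petal meets $\nu(u)$ for some $u\in Z$, or $E^0$ would have been discarded. This proves the claim.

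These paths use no edge of any member of $\mathcal E$. Indeed, a path using such an edge would contain two boundary vertices of that member, whereas each kernel vertex starts its own path, as does each vertex of the petal of $E$. Among the $\lambda!+1$ members, two induce the same bijection from their boundaries to $Z$. Every vertex that they share with $\partial B$ lies in $Z$ and so is a trivial path. These two members are twins in $B$, and hence in $A$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iso}}
Fix a large $N$. Applying Lemma \ref{lem:twin} $N$ times, with the constants chosen in the reverse order, we find sides $A_0\subsetneq\cdots\subsetneq A_N=A$ such that $A_{j-1}$ has a twin in $A_j$ and $|V(A_{j-1})\cap\partial A_j|<t$.

For $a<b$, the set $Y(a,b)=V(A_a)\cap\partial A_b$ has size less than $t$, increases with $a$, and decreases with $b$. By Ramsey's theorem, there is a long subsequence on which its size is constant. On this subsequence the set itself is then a constant $Y$. Retain every second term.

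If $a<b$ are consecutive retained indices, then $Y(a+1,b)=Y$ by monotonicity. Extend the twin of $A_a$ in $A_{a+1}$ by a tight linkage of $A_{a+1}$ in $A_b$. The resulting twin is clean, since $A_{a+1}$ meets $\partial A_b$ only in $Y$, whose vertices are trivial paths.

For $N$ large, we thus have a strictly increasing chain $E_0,\ldots,E_{k(k+1)}$ to each stretch of which Lemma \ref{lem:closing} applies. Write $P_j=E_{j(k+1)}$. The side $P_{j-1}$ has a closing that is monotone at $V(\Gamma\setminus P_j)$ and avoids some edge $e_j\in P_j$.

Starting with the identity, apply Lemma \ref{lem:peel} to $P_{j-1}\subseteq P_j$ for $j=k,\ldots,1$, taking each $\psi_\beta$ to be the identity. The maps removed at stage $j$ take values in $D_k(\Gamma-e_j)$, and the final remainder takes values in $D_k(\Gamma\setminus P_0)$. Hence $\Gamma$ is reducible. \qed

\section{Clique minors}\label{sec:cliques}

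It remains to prove Proposition \ref{prop:clique}. Here a closing may have to travel far from its side, so the particles outside the side must be moved out of its way. We do this by induction on $k$, using a stronger statement. A \emph{clique model} is a collection of disjoint, connected, pairwise adjacent sets of vertices, again called branch sets.

\begin{proposition}\label{prop:few}
For all $k,r\geq0$, there is a number $s(k,r)$ with the following property. Given a graph $\Gamma$, a clique model in it, and a set $R$ of at most $r$ vertices, the identity of $D_k(\Gamma)$ is a sum of chain maps, each monotone at $R$ and with image in $D_k(\Gamma')$ for a subgraph $\Gamma'$ meeting at most $s(k,r)$ branch sets.
\end{proposition}

Proposition \ref{prop:clique} follows on taking $t>s(k,0)$.

\subsection{Linking to a clique}
Fix a clique model. The vertex sets considered below have bounded size, and we always assume that the number of branch sets is much larger.

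The branch sets missing a vertex set $S$ lie in one component $\Omega(S)$ of $\Gamma-S$. We say that $S$ \emph{covers} $X$ if $X\cap\Omega(S)=\varnothing$, and that $S$ \emph{hides} $v$ if $v\notin S\cup\Omega(S)$. If $S'$ covers $S$, then $\Omega(S')\subseteq\Omega(S)$. Let $A(S)$ be the side consisting of the edges with no end in $\Omega(S)$. Its boundary lies in $S$, and it meets only branch sets that meet $S$.

\begin{theorem}[Robertson--Seymour {\cite[\S5]{RS13}}]\label{thm:RS}
Suppose that there are at least $2|Z|$ branch sets and that no set of fewer than $|Z|$ vertices covers $Z$. For every partition of $Z$ into nonempty classes, there are disjoint connected subgraphs, each meeting $Z$ in exactly one of the classes.
\end{theorem}

\begin{lemma}\label{lem:rooted}
Let $m\geq2$, and suppose that no set of fewer than $z=|Z|$ vertices covers $Z$. If there are sufficiently many branch sets in terms of $z$ and $m$, then there is a new clique model with $z+m$ branch sets, $z$ of which contain one vertex of $Z$ each. The number of original branch sets that it meets is bounded in terms of $z$ and $m$.
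\end{lemma}
\begin{proof}
Choose $z$ disjoint groups of $z$ branch sets, and a vertex in each of these branch sets. A set of fewer than $z$ vertices misses a branch set in each group. By Menger's theorem, $Z$ is therefore joined to the chosen vertices of each group by $z$ disjoint paths. Cut each path off as soon as it has met $z$ different branch sets, if it ever does. Let $\Gamma_0$ be the union of these shortened paths, the branch sets they meet, and the branch sets of the groups.

For each edge of $K_{z+m}$, choose two further branch sets, all distinct, and an edge of $\Gamma$ joining them. Let $Z'$ consist of $Z$ and the ends of these edges. Let $\Gamma_1$ be the subgraph induced on $\Gamma_0$, these branch sets, and $2|Z'|$ more.

Suppose that a set $W$ with $|W|<|Z'|$ covers $Z'$ in $\Gamma_1$. It meets each branch set containing a vertex of $Z'\setminus Z$, so it has fewer than $z$ vertices in $\Gamma_0$. Thus it misses some group, as well as one of the shortened paths constructed for that group. This path meets a branch set missing $W$, so its initial vertex lies in $\Omega(W)$, a contradiction.

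Apply Theorem \ref{thm:RS} in $\Gamma_1$, with one class for each vertex of $K_{z+m}$. A class contains the corresponding ends of the chosen edges and, for $z$ of the classes, one vertex of $Z$.
\end{proof}

The next lemma enlarges a set until it can be joined to the clique in a redundant way.

\begin{lemma}\label{lem:redundant}
Let $b\geq1$, and let $s$ be a nondecreasing function. Given $S_0$ with $|S_0|\leq b$ and sufficiently many branch sets, there are disjoint vertex sets $S$ and $T$ with the following properties. Writing $S^+=S\cup T$, both $|S^+|$ and the required number of branch sets are bounded in terms of $b$ and $s$.
\begin{enumerate}
\item The set $S$ covers $S_0$. Each vertex of $T$ lies in $\Omega(S)$ and has a neighbor in $\Omega(S^+)$.
\item No set $S\cup W$ with $|W|<|T|$ covers $T$.
\item For every $W\subseteq T$ with $|W|\leq s(|S|)$, there are disjoint paths in $A(S^+)$, one from each vertex of $S$ to $T\setminus W$, meeting $S^+$ only at their ends.
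\end{enumerate}
\end{lemma}
\begin{proof}
Define $N(x)=x+2s(x)+1$, $b_0=b$, and $b_{i+1}=b_iN(b_i)$. Put $M=b_{b+1}$. Call a vertex \emph{weak} if it is hidden by a set of at most $M$ vertices.

Start with $S=S_0$ and $i=0$. If some set of size at most $b_{i+1}$ covers $S$ and has fewer weak vertices than $S$, replace $S$ by it and increase $i$. This process stops with $i\leq b$. Put $N=N(b_i)$. Any set of size less than $N|S|$ that covers $S$ contains all the non-weak vertices of $S$, and it has at least as many weak vertices as $S$ does.

Given a set $Q$, assign capacity $N$ to the vertices of $S$ and to the vertices hidden by $Q$, and capacity $1$ to all others. We claim that, for some $Q$ of bounded size, no set of total capacity less than $N|S|$ covers $S$.

Start with $Q=S$, and suppose that the least capacity of a set covering $S$ is less than $N|S|$. By the preceding paragraph, every set attaining this minimum contains a weak vertex of capacity $1$. Choose such a set $W$ with $\Omega(W)$ minimal. The capacity of the neighborhood of a vertex set is submodular, so $\Omega(W)\subseteq\Omega(W')$ for every other minimizer $W'$. Each vertex of $W'$ thus lies in $W$ or is hidden by $W$.

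For each weak vertex of $W$, choose a set of size at most $M$ hiding it. Let $Q'$ be the union of these sets with $Q$ and $W$, and replace $Q$ by the set of neighbors of $\Omega(Q')$. The new $Q$ hides every vertex hidden by any of the sets just listed. Hence no capacity decreases, and the capacity of every minimizer increases. The claim follows after at most $N|S|$ rounds, in each of which $|Q|$ grows by at most $M+M^2$.

Choose a target vertex in each branch set missing $S\cup Q$. A set of capacity less than $N|S|$ separating $S$ from the targets would cover $S$. By Menger's theorem, there are thus $N|S|$ paths from $S$ to the targets that respect the capacities. Each vertex of $S$ starts $N$ of them and lies on no others, and they end in distinct branch sets.

Let $X$ consist of $Q$ and the second vertices of these paths. Choose $T$ of least size such that $S\cup T$ covers $X$. Minimality gives (1) and (2). In particular, no vertex of $T$ is hidden by $Q$, so each has capacity $1$.

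If (3) fails for $W$, then some set $W'$ with $|W'|<|S|$ meets every path in $A(S^+)-W$ from $S$ to $T\setminus W$. At least $N-|W|$ of our $N|S|$ paths avoid $W\cup W'$. Since $N-|W|>|W|+|W'|$, one of them ends in a branch set missing $W\cup W'$. Continue it through this branch set into one that also misses $S^+$.

The resulting walk never returns to $S$, has its second vertex outside $\Omega(S^+)$, and ends in $\Omega(S^+)$. It therefore reaches $T$ before entering $\Omega(S^+)$. This initial segment lies in $A(S^+)$ and avoids $W\cup W'$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}
The case $k=0$ is trivial. Fix $k$ and $r$, and assume the result for fewer particles and all values of the second parameter. Choose a nondecreasing function $s$ with $s(x)\geq\max\{1,s(k',x+r)\}$ for all $k'<k$. The main step is the removal of one edge.

\begin{lemma}\label{lem:edge}
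There are $t_0$ and $s_0$, depending only on $k$ and $r$, with the following property. If the clique model $\cK$ has at least $t_0$ branch sets, then, for every edge $e$, the identity of $D_k(\Gamma)$ is a sum of chain maps monotone at $R$. One of them takes values in $D_k(\Gamma-e)$, and each of the others takes values in $D_k(\Gamma')$ for a subgraph $\Gamma'$ whose edges meet at most $s_0$ branch sets.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:redundant} to the union of $R$ and the ends of $e$, obtaining $S_1$ and $T_1$. Apply it again to $S_1^+$, and continue $k$ times. We obtain sides
\[e\in A(S_1)\subseteq A(S_1^+)\subseteq A(S_2)\subseteq\cdots\subseteq A(S_k^+),\]
and every $S_j$ covers $R$. Starting with the identity, we will apply Lemma \ref{lem:peel} to $A(S_j)\subseteq A(S_j^+)$ for $j=k,\ldots,1$. The final remainder will take values in $D_k(\Gamma-e)$. It suffices to construct the data required at stage $j$, so we drop the subscript and write $A\subseteq A^+$.

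Let $\Gamma^o=\Gamma\setminus A^+$, and let $\cK^o$ consist of the branch sets missing $S^+$. By Lemma \ref{lem:redundant}(2), no set of fewer than $|T|$ vertices covers $T$ in $\Gamma^o-S$. Lemma \ref{lem:rooted} gives a clique model $\cK'$ in $\Gamma^o-S$ with one branch set for each vertex of $T$ and $s(|S|)+k$ additional branch sets. It lies in $T\cup\Omega(S^+)$ and meets boundedly many members of $\cK$.

\emph{The outer particles.} Apply the induction hypothesis to $\Gamma^o$ and $\cK^o$, requiring monotonicity at $S\cup R$. We obtain maps into subgraphs $\Gamma_\alpha$, each meeting at most $s(|S|)$ members of $\cK^o$. Next, apply it to the union of $\Gamma_\alpha$ and the subgraph of $\Gamma^o$ induced on $\cK'$, this time with the model $\cK'$.

Composing, we write the identity of $D_{I^c}(\Gamma^o)$ as a sum of chain maps $\psi_\beta$ that are monotone at $S\cup R$. Each has image in a subgraph $\Gamma_\beta$ that meets at most $s(|S|)$ members of $\cK'$ and boundedly many members of $\cK$.

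\emph{The closings.} Fix $\beta$, and let $W\subseteq T$ consist of the vertices whose branch sets in $\cK'$ meet $\Gamma_\beta$. Take the paths given by Lemma \ref{lem:redundant}(3). For $v\in S$, let $Q_v$ be the union of the path from $v$ and the member of $\cK'$ containing its last vertex. The sets $Q_v$ are disjoint and connected, and $Q_v\setminus\{v\}$ lies in $\Omega(S)$ and misses $\Gamma_\beta$.

Among the additional members of $\cK'$, choose $P_1,\ldots,P_k$ missing $\Gamma_\beta$. Choose vertices $p_i\in P_i$ and oriented paths $\gamma_{v,i}$ from $v$ to $p_i$ with vertices in $Q_v\cup P_i$. For a vertex $u$ in $A$, put $\gamma_{u,i}=0$. Define $\sigma_i$ on a vertex $u$ in $A$, and on an edge $a\in A$ oriented from $u'$ to $u''$, by
\[\sigma_i(u)=u-p_i,\qquad \sigma_i(a)=a+\gamma_{u'',i}-\gamma_{u',i}.\]
This is a chain map $C(\Gamma)/C(\Gamma\setminus A)\to C(\Gamma)$, right inverse to the projection.

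Disjoint cells use different sets $Q_v$, and different particles use different sets $P_i$. Hence $\bigotimes_{i\in I}\sigma_i$ carries disjoint tuples to combinations of disjoint tuples, and so defines a closing $\sigma_\beta$ of $A$. It is monotone at $V(\Gamma_\beta)$ by construction, and at $R$ because $S$ covers $R$.

Lemma \ref{lem:peel} now applies. Each resulting map $z_\beta$ is monotone at $R$ and takes values in the union of $A^+$, the subgraph induced on $\cK'$, and $\Gamma_\beta$. The edges of this union meet boundedly many members of $\cK$.
\end{proof}

To finish, enumerate the branch sets as $B_1,\ldots,B_t$. We may assume that $t\geq t_0$, since otherwise the identity itself meets the required bound.

Using Lemma \ref{lem:edge}, remove one at a time the edges having an end outside the model, at each step composing the remainder with the decomposition for the smaller graph. Then remove the edges meeting $B_1$, using the model $B_2,\ldots,B_t$. Continue with $B_2$, and so on, until only $t_0$ branch sets remain.

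We have written the identity as a sum of chain maps that are monotone at $R$ and take values in subgraphs whose edges meet at most $\max\{s_0+1,t_0\}$ branch sets. The splitting of Remark \ref{rem:isolated} is monotone, and it reduces us to subgraphs with at most $k$ isolated vertices. We may therefore take $s(k,r)=\max\{s_0+1,t_0\}+k$. \qed

\end{document}
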